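\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\V{{\mathbb V}}
\def\M{{\mathcal M}}
\def\PP{{\mathcal P}}
\def\UU{{\mathcal U}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title[Isogenous superelliptic Jacobians]{Isogenous superelliptic Jacobians over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

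\begin{abstract}
Let $p\ge 17$ be a prime and $n\ge 5$ an integer prime to $p$. For all but finitely many such pairs $(p,n)$ we prove a Torelli theorem up to isogeny for the curves $y^p=f(x)$, $\deg f=n$, over number fields of bounded degree. If $f$ lies outside a fixed proper closed subvariety, then, with finitely many exceptions, no other curve of this form and of bounded degree has an isogenous Jacobian. Nothing is assumed about Galois groups, heights, primes of bad reduction, or the degree of the isogeny. In fact, the curve is already determined by the $\ell$-adic Tate module of its Jacobian, viewed as a representation of the covering group and of one decomposition group at a suitable prime $\ell$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We study the extent to which a superelliptic curve $y^p=f(x)$ over a number field can be recovered from the isogeny class of its Jacobian. In Zarhin's work on homomorphisms of such Jacobians \cite{ZarhinNI,ZarhinCS}, the polynomials are required to be general in an arithmetic sense: their Galois groups must be large. We show that, for $p\ge17$ and all but finitely many pairs $(p,\deg f)$, it suffices to be general in the sense of the Zariski topology.

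We first fix the notation. Let $p$ be an odd prime, $\zeta$ a primitive $p$th root of unity, and $E=\Q(\zeta)$. Let $n\ge5$ be an integer {\sl not divisible by} $p$. (If $p$ divides the degree of a polynomial, one lowers the degree by one by moving a root to infinity.) Let $\PP_n$ be the $\Q$-variety of polynomials of degree $n$ with distinct roots. For a point $f$ of $\PP_n$, let $C_f$ be the smooth projective curve with affine equation
$$y^p=f(x),$$
and let $J_f$ be its Jacobian. The automorphism $\delta\colon(x,y)\mapsto(x,\zeta y)$ generates a subring $\Z[\delta]\cong\Z[\zeta]$ of $\End(J_f)$. Isomorphisms of curves and homomorphisms of abelian varieties are taken over an algebraic closure of the ground field. We write $\PP_n(d)$ for the set of $f\in\PP_n(\bar\Q)$ whose coefficients generate a field of degree at most $d$.

Throughout the paper we assume that
\begin{equation}\label{range}
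\text{either}\quad p>900,\qquad\text{or}\quad p\ge17\ \text{ and }\ n\ge25000 .
\end{equation}
Here is our main result.

\begin{thm}\label{main}
There is a dense Zariski open subset $\UU\subset\PP_n$, defined over $\Q$ and depending only on $p$ and $n$, with the following property. For every $d\ge1$ there is a finite set $\mathcal E_d$ of isomorphism classes of curves such that, if
$$f\in\UU\cap\PP_n(d),\qquad C_f\notin\mathcal E_d,\qquad g\in\PP_n(d),$$
and $J_f$ is isogenous to $J_g$, then $C_f\cong C_g$.
\end{thm}

The polynomial $g$ need not lie in $\UU$, and the isogeny need not commute with $\delta$. In the first range of \eqref{range} we obtain all homomorphisms.

\begin{thm}\label{homs}
Suppose that $p>900$. Then $\mathcal E_d$ may be chosen so that, for $f\in\UU\cap\PP_n(d)$ with $C_f\notin\mathcal E_d$ and for all $g\in\PP_n(d)$,
$$\Hom(J_f,J_g)\cong\begin{cases}\Z[\zeta]&\text{if }C_f\cong C_g,\\ 0&\text{otherwise.}\end{cases}$$
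\end{thm}

The reason for these theorems is local. Tate's isogeny theorem is false for $\ell$-adic Tate modules $V_\ell$ over $\ell$-adic fields. Nevertheless, one such module determines a general superelliptic curve.

\begin{thm}\label{local}
Let $\ell$ be an odd prime that is a primitive root modulo $p$, and let $L$ be a finite extension of $\Q_\ell(\zeta)$. There is a finite set $\mathcal E_L$ of isomorphism classes of curves with the following property. Suppose that $f\in\UU(L)$, $C_f\notin\mathcal E_L$, $g\in\PP_n(L)$, and that there is an isomorphism $V_\ell(J_f)\cong V_\ell(J_g)$ commuting with $\delta$ and with $\Gal(\bar L/L)$. Then $C_f\cong C_g$.
\end{thm}

\begin{rems}
\begin{itemize}
\item[(i)] Zarhin \cite{ZarhinNI} gives criteria for $J_f$ and $J_g$ to be non-isogenous in terms of the Galois groups and splitting fields of both polynomials. In \cite{ZarhinCS} he proves that $\End(J_f)=\Z[\delta]$ for many doubly transitive Galois groups; see \cite{Garnek} for the image of Galois. For a given $f$, criteria of this kind do not cover all $g$.
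\item[(ii)] Theorems of Torelli type up to isogeny are known for {\sl very general} complex curves \cite{BP,NP}. They exclude countably many subvarieties, and so give no information on points over $\bar\Q$.
\item[(iii)] For a {\sl one-parameter} family of pairs $(f,g)$ that is not generically isogenous, the theorem of Cadoret and Tamagawa \cite{CT} shows that only finitely many members of bounded degree are isogenous. Over bases of higher dimension, Maulik and Poonen \cite{MP} show that such jumping loci are $\ell$-adically nowhere dense among the points of good reduction. That does not bound their Zariski closure.
\item[(iv)] Positive-dimensional families of isogenous pairs do exist, for instance for $n=7$ \cite{Smith}. This is why $\UU$ appears.
\item[(v)] Our proof does not compute $\UU$ or $\mathcal E_d$, and it does not cover $p\le13$. The Zilber--Pink conjecture suggests that the bound on the degree is unnecessary. We do not prove this.
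\end{itemize}
\end{rems}

\begin{rem}
The idea of the proof is as follows. The de Rham cohomology of $C_f$ is a sum of $p-1$ eigenspaces for $\delta$, each with its own Hodge subspace. An isogeny commuting with $\delta$ matches these with the Hodge subspaces for $C_g$ by means of $p-1$ unknown matrices. By itself this is no condition at all. Over an $\ell$-adic field, however, the crystalline Frobenius permutes the eigenspaces, and so the matrices are Galois conjugate to one another. Hence a {\sl single} matrix has to match many Hodge subspaces, attached to different eigenspaces and to different conjugates of $(f,g)$. This system is overdetermined, and the Ax--Schanuel theorem applies to it.

The combination of $\ell$-adic period maps, the semilinearity of Frobenius and the Ax--Schanuel theorem is due to Lawrence and Venkatesh \cite{LV}, who treat integral points. Regarding a point and its Frobenius conjugates as independent variables goes back to Buium \cite{Buium}. The passage from one eigenspace to the next by Frobenius is also used by Dolce and Tropeano \cite{DT}, for covers of growing degree with a fixed branch locus. Section \ref{generic} follows the infinitesimal approach of \cite{NP}.
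\end{rem}

In Section \ref{covers} we describe the monodromy of the eigenspaces and decide when two of them can be isomorphic. Section \ref{generic} treats isogenies of the generic curve. In Section \ref{periods} we rule out certain relations between periods and construct $\UU$. In Section \ref{ladic} we show that infinitely many exceptional points over an $\ell$-adic field would produce such a relation. The three theorems are proved in Section \ref{proofs}.

\section{Cyclic covers and their monodromy}\label{covers}

Put
$$N=n-1,\qquad s=n-2 .$$
Let $\M$ be the $s$-dimensional $\Q$-variety of tuples $\alpha=(\alpha_1,\dots,\alpha_n)$ with distinct entries and $\alpha_1=0$, $\alpha_2=1$. Adding the point $\alpha_0=\infty$ identifies $\M$ with the moduli space $M_{0,n+1}$. We write $C_\alpha$ and $J_\alpha$ for the curve and the Jacobian attached to $f=\prod_{i\ge1}(x-\alpha_i)$. A point of $\M$ is called {\sl generic} if $\alpha_3,\dots,\alpha_n$ are algebraically independent over $\Q$.

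The groups $H^1(C_\alpha,\Q)$ form a local system $\V$ of $N$-dimensional $E$-vector spaces. Its de Rham bundle is $\bigoplus_{a\in\F_p^*}H_a$, where $\delta$ acts on $H_a$ by $\zeta^{-a}$. We represent $a$ by an integer between $1$ and $p-1$. The classes of $x^i\,dx/y^a$, $0\le i<N$, form a basis of $H_a$, and the Hodge subbundle is
$$F_a=\{P(x)\,dx/y^a\mid\deg P<h_a\},\qquad h_a=\left[\frac{na}{p}\right].$$
The bundles $H_a$ and $H_{-a}$ are dual, and $h_a+h_{-a}=N$. It is important for us that $H_a$, $F_a$ and the Gauss--Manin connection $\nabla$ are all {\sl defined over} $\Q$.

The cotangent space of $\M$ consists of the quadratic differentials $Q(x)\,dx^2/f(x)$ with $\deg Q\le n-3$. Up to a nonzero constant, the derivative of $F_a$ along a tangent vector $\xi$ is the bilinear form
\begin{equation}\label{higgs}
F_a\times F_{-a}\to\C,\qquad(P_1,P_2)\mapsto\xi(P_1P_2).
\end{equation}
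If $0<h_a<N$, the products $P_1P_2$ span the cotangent space. Hence the period map is an immersion.

\begin{lem}\label{multiplier}
Let $b\in\F_p^*$, $b\ne1$. Then $N/5<|h_a-h_{ab}|<N$ for some $a$.
\end{lem}

\begin{proof}
Choose $a$ with $(b-1)a\equiv(p-1)/2\bmod p$. The representatives of $a$ and $ab$ differ by $(p\pm1)/2$, which lies between $2p/5$ and $3p/5$. Therefore $2n/5-1<|h_a-h_{ab}|<3n/5+1$. It remains to use $n\ge5$.
\end{proof}

By the {\sl monodromy group} of a polarizable variation of $\Z$-Hodge structures on a smooth variety we mean the identity component of the Zariski closure of the image of the fundamental group. It is semisimple \cite[4.2.9]{HodgeII}. The next lemma is well known.

\begin{lem}\label{burau}
The monodromy group of $\V$ acts on each $H_a$ through $\SL_N$.
\end{lem}

\begin{proof}
Let $G$ be the image in question. It does not change if we replace $\M$ by the space of all monic polynomials in $\PP_n$. The braid group then acts on $H_a$ by the reduced Burau representation at a primitive $p$th root of unity $q$ \cite{McMullen}. Thus there are a basis $e_1,\dots,e_N$ and linear forms $\phi_i$ such that the standard generators act by $\sigma_i(v)=v+\phi_i(v)e_i$. Here
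$$\phi_i(e_i)=-1-q,\qquad\phi_i(e_{i+1})\phi_{i+1}(e_i)=q,\qquad\phi_i(e_j)=0\ \text{ for }|i-j|>1.$$
The determinant of $(\phi_i(e_j))$ is $\pm(1+q+\dots+q^{n-1})\ne0$.

The elements $\sigma_i,\sigma_{i+1}$ act irreducibly on the plane $\langle e_i,e_{i+1}\rangle$, and trivially on its complement $\ker\phi_i\cap\ker\phi_{i+1}$. Their images in $\mathrm{PGL}_2$ have order $2p>5$, so they generate a Zariski dense subgroup. Hence $G$ contains the group $\SL_2$ of this plane.

It follows that, for each $i$, a $G$-stable subspace either contains $e_i$ and $e_{i+1}$ or is killed by $\phi_i$ and $\phi_{i+1}$. Since $\phi_i(e_i)\ne0$, the same alternative holds for all $i$. So $G$ is irreducible. Finally, an irreducible connected semisimple group normalized by a pseudo-reflection of determinant $\ne\pm1$ is $\SL_N$ \cite[Th.~1.4]{Katz}, and $\det\sigma_1=-q$.
\end{proof}

\begin{lem}\label{linked}
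Let $Y$ be a smooth irreducible complex variety with finitely many morphisms to $\M$. Let $G$ be the monodromy group of the direct sum of the pullbacks of $\V$. Let $\alpha,\beta$ be two of the morphisms, possibly equal. Suppose that $G$ acts on $\alpha^*H_a$ through $\SL_N$, and let $\mathfrak s\cong\mathfrak{sl}_N$ be the corresponding ideal of $\mathrm{Lie}(G_\C)$.

If $\mathfrak s$ acts nontrivially on $\beta^*H_{a'}$, then $a'=\pm a$, and for every $z\in Y(\C)$ there is an isogeny $J_{\alpha(z)}\to J_{\beta(z)}$ commuting with $\delta$.
\end{lem}

\begin{proof}
A nontrivial $N$-dimensional representation of $\mathfrak{sl}_N$ is the standard one or its dual. The other simple ideals commute with $\mathfrak s$, so they act trivially on $\beta^*H_{a'}$. After replacing $Y$ by a finite \'etale cover, we therefore have an isomorphism of local systems $\alpha^*H_a\cong\beta^*H_{ab}$, where $ab=\pm a'$.

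These local systems are obtained from $E$-local systems by extension of scalars. Conjugating the coefficients gives $\alpha^*H_c\cong\beta^*H_{cb}$ for all $c\in\F_p^*$. An irreducible local system carries at most one polarizable complex variation of Hodge structure, up to renumbering \cite[1.13]{DeligneFin}. So for each $c$, either $h_c=h_{cb}$, or both numbers lie in $\{0,N\}$. By Lemma \ref{multiplier}, $b=1$.

Thus $\alpha^*\V\cong\beta^*\V$ as $E$-local systems. This isomorphism preserves $F_c$: by the same uniqueness if $0<h_c<N$, and trivially otherwise. A multiple of it comes from an isogeny at every point.
\end{proof}

\begin{cor}\label{full}
Let $Y$ be a smooth irreducible complex variety, and $\alpha\colon Y\to\M$ a nonconstant morphism whose image contains a generic point. Then the monodromy group acts on each $\alpha^*H_a$ through $\SL_N$.
\end{cor}

\begin{proof}
Let $S$ be the special unitary group of a fibre of $\V$, viewed as a group over $\Q$. It is almost $\Q$-simple, and $S_\C$ is a product of copies of $\SL_N$ indexed by $\F_p^*/\{\pm1\}$. By Lemmas \ref{burau} and \ref{linked}, $S$ is the monodromy group of $\V$ on $\M$. Hence it is also the derived group of the Mumford--Tate group at a very general point.

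The same holds at every generic point, because $\Aut(\C)$ permutes the generic points transitively and Hodge classes on abelian varieties are absolute \cite{DeligneAH}. By \cite[Th.~1]{Andre}, the monodromy group of $\alpha^*\V$ is a normal $\Q$-subgroup of $S$. It is nontrivial, since the period map is nonconstant on $Y$. So it equals $S$.
\end{proof}

\section{Isogenies of generic superelliptic Jacobians}\label{generic}

\begin{prop}\label{torelli}
Let $\alpha,\beta\in\M(\C)$, with $\alpha$ generic. If there is an isogeny between $J_\alpha$ and $J_\beta$ commuting with $\delta$, then $C_\alpha\cong C_\beta$.
\end{prop}

\begin{proof}
Spread out $\alpha$, $\beta$ and the isogeny over a $\bar\Q$-variety that is smooth over $\M$ by means of $\alpha$. Take a local analytic section through the given point. We may then regard $\beta$ as a holomorphic function of $\alpha$ on a small ball, with horizontal isomorphisms
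$$u\colon H_a(\alpha)\to H_a(\beta),\qquad u(F_a(\alpha))=F_a(\beta).$$
Put $a_1=(p-1)/2$, and choose $a_2$ with $3/5\le a_2/p<4/5$. Then
$$2\le h_{a_1}\le N-2,\qquad 3\le h_{a_2}\le N-1.$$

{\bf Step 1}. We identify the two projective lines. For $a=a_1$, the form \eqref{higgs} is a Hankel matrix with at least two rows and two columns. It has rank one exactly when $\xi$ is a nonzero multiple of evaluation at a point of $\mathbb P^1$. These vectors form a rational normal curve in the projectivized tangent space.

The differential of $\alpha\mapsto\beta$ respects \eqref{higgs}. So it is bijective and maps one rational normal curve onto the other. This gives an isomorphism between the lines $C_\alpha/\langle\delta\rangle$ and $C_\beta/\langle\delta\rangle$, depending holomorphically on $\alpha$.

We use it to place both sets of branch points on one line, and choose a coordinate in which they are all finite. From now on $\alpha=(\alpha_0,\dots,\alpha_n)$ varies in an open subset of $\C^{n+1}$, and $\beta=(\beta_0,\dots,\beta_n)$ is a holomorphic function of it. The points $\alpha_0,\beta_0$ are the former points at infinity. For $a\in\{a_1,a_2\}$ put
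$$m_0=h_a+1-\frac{na}{p},\qquad m_1=\dots=m_n=\frac ap,$$
$$\Psi_\alpha=\prod_{i=0}^n(x-\alpha_i)^{-m_i},\qquad\psi^a_\alpha(x)=\sum_{i=0}^n\frac{m_i}{x-\alpha_i}.$$
Then $F_a(\alpha)$ consists of the forms $P\Psi_\alpha\,dx$ with $\deg P<h_a$.

If $\xi$ is evaluation at $z$, the left kernel of \eqref{higgs} is $\{P\mid P(z)=0\}$. The map $u$ preserves all these hyperplanes. Hence
\begin{equation}\label{scalar}
u(P\Psi_\alpha\,dx)=\kappa_a\,P\Psi_\beta\,dx,
\end{equation}
where $\kappa_a$ is a nowhere vanishing function of $\alpha$, independent of $P$.

{\bf Step 2}. We differentiate \eqref{scalar}. Fix $\alpha$, and fix $z\in\C$ distinct from all $\alpha_i$ and $\beta_i$. Let $\xi_z(\alpha)$ be the tangent vector with components $1/(z-\alpha_i)$. Its pairing with $Q\,dx^2/\prod(x-\alpha_i)$ is $Q(z)/\prod(z-\alpha_i)$. By Step 1, the differential of $\alpha\mapsto\beta$ sends it to
$$c\,\xi_z(\beta)+(v(\beta_i))_i ,$$
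where $c\in\C^*$ and $v$ is a polynomial of degree at most $2$. The second term is an infinitesimal change of coordinate. Neither $c$ nor $v$ depends on $a$.

Take $P=(x-z)R$ with $\deg R\le h_a-2$. We have
$$\sum_i\frac{m_i}{(x-\alpha_i)(z-\alpha_i)}=\frac{\psi^a_\alpha(z)-\psi^a_\alpha(x)}{x-z},\qquad d(R\Psi_\alpha)=(R'-\psi^a_\alpha R)\Psi_\alpha\,dx .$$
Therefore, in cohomology,
$$\nabla_{\xi_z(\alpha)}(P\Psi_\alpha\,dx)=\bigl(\psi^a_\alpha(z)R-R'\bigr)\Psi_\alpha\,dx .$$
Similarly, $\sum m_iv(\beta_i)/(x-\beta_i)=v\psi^a_\beta-v_1$ for a polynomial $v_1$. Modulo $d(vP\Psi_\beta)$, the derivative of $P\Psi_\beta\,dx$ along $(v(\beta_i))_i$ is $((vP)'-v_1P)\Psi_\beta\,dx$. This polynomial has degree less than $h_a$, because $\sum m_i=h_a+1$.

Thus the derivative of \eqref{scalar} along $\xi_z(\alpha)$ is an equality in $F_a(\beta)$, that is, an equality of polynomials. At $x=z$ the multiples of $P$ vanish, and we obtain
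$$\psi^a_\alpha(z)R(z)-R'(z)=c\bigl(\psi^a_\beta(z)R(z)-R'(z)\bigr)+v(z)R(z).$$

{\bf Step 3}. Taking $a=a_2$ and $R=x-z$ gives $c=1$. Taking $R=1$ then gives $\psi^a_\alpha(z)-\psi^a_\beta(z)=v(z)$ for both values of $a$. Since $z$ was arbitrary,
$$\psi^{a_2}_\alpha-\psi^{a_1}_\alpha=\psi^{a_2}_\beta-\psi^{a_1}_\beta$$
as rational functions. Multiply their residues by $p$, reduce modulo $p$ and divide by $a_2-a_1$. We get a congruence of divisors
$$\sum_{i\ge1}[\alpha_i]-n[\alpha_0]\equiv\sum_{i\ge1}[\beta_i]-n[\beta_0]\pmod p .$$
Hence the two Kummer extensions of $\C(x)$ coincide.
\end{proof}

\section{Algebraic relations between periods}\label{periods}

We begin with the inequalities that account for \eqref{range}. Put
$$\Sigma=\frac1N\sum_{a=1}^{(p-1)/2}h_a=\frac1N\sum_{a\in\F_p^*/\{\pm1\}}\min(h_a,N-h_a).$$

\begin{lem}\label{numbers}
There are positive integers $r,m,w_0$ with $mr\ge(p-1)/2$ and $w_0-1\le N/5$ such that
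\begin{align}
w_0(N-w_0)(\Sigma-2m)&\ge2rs,\label{first}\\
(\Sigma/2-m)N^2&\ge4rs+\tfrac12(p-1)(w_0-1)N.\label{second}
\end{align}
If $p>900$, one may take $w_0=1$.
\end{lem}

\begin{proof}
The integral $\int_0^{1/2}[nt]\,dt$ equals $(n-1)^2/(8n)$ for odd $n$ and $(n-2)/8$ for even $n$. In both cases it is at least $N/10$. Comparing the sum with the integral gives $\Sigma\ge p/10-1/4$. If $p>900$, take $w_0=1$ and $m=r=\lceil\sqrt{p/2}\,\rceil$. Then $\Sigma\ge4r$, and both inequalities follow, because $4s\le N^2$.

Now let $p\ge17$ and $n\ge25000$. Take $m=1$, $r=(p-1)/2$ and $w_0=151$. We have
$$\Sigma-2\ge\frac{p^2-1}{8p}-2-\frac p{2N}\ge\frac p{145}-\frac p{2N}\ge\frac p{150}.$$
So \eqref{first} follows from $151(N-151)\ge150N$, and \eqref{second} follows from $N/300\ge77$.
\end{proof}

We fix such $r,m,w_0$, with $w_0=1$ if $p>900$. A {\sl pattern} consists of a set $A\subset\F_p^*$ of representatives modulo $\pm1$, a partition of $A$ into at most $m$ {\sl blocks}, and a map $j\colon A\to\{0,\dots,r-1\}$.

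Let $(\Omega,\partial)$ be a differential field of characteristic zero, and let $\alpha\in\M(\Omega)$. The $\Omega$-vector space $H_a(\alpha)$ inherits a connection from $\nabla$. If it has a horizontal basis, the subspace of $\Omega^N$ that represents $F_a(\alpha)$ in this basis is called an {\sl $a$-period} of $\alpha$.

\begin{defn}\label{relation}
Fix a pattern. A {\sl system} over $\Omega$ consists of points $\alpha^{(0)},\dots,\alpha^{(r-1)}\in\M(\Omega)$ and, for each $a\in A$, an $a$-period $P_a$ of $\alpha^{(j(a))}$ and a matrix
$$M_a=\prod_{i=1}^s\exp(\lambda_{j(a),i}\,R_{a,i}).$$
Here the $\lambda_{j,i}$ are $rs$ elements of $\Omega$, and the $R_{a,i}\in\Mat_N(\Omega)$ are nilpotent matrices with $\partial R_{a,i}=0$.

A {\sl relation} is a system with $\partial\alpha^{(j)}\ne0$ for all $j$, together with data of one of the following two kinds.
\begin{itemize}
\item[(I)] An integer $w$ with $w_0\le w\le N-w_0$ and, for each block $B$, an idempotent $e_B\in\Mat_N(\Omega)$ of rank $w$ that preserves $M_aP_a$ for all $a\in B$.
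\item[(II)] A second system $(\beta^{(j)},P'_a,M'_a)$ with $C_{\alpha^{(j)}}\not\cong C_{\beta^{(j)}}$ for all $j$ and, for each block $B$, a matrix $u_B\in\Mat_N(\Omega)$ of rank $>N-w_0$ such that
$$u_BM'_aP'_a\subset M_aP_a\qquad\text{for all }a\in B.$$
\end{itemize}
\end{defn}

The matrices $M_a$ will account for bad reduction. We use the Ax--Schanuel theorem in the following form \cite[Th.~1.1]{BT}; see also \cite[Sect.~9]{LV}.

\begin{thm}[Bakker--Tsimerman]\label{AS}
Let $Y$ be a smooth irreducible quasi-projective complex variety carrying a polarizable variation of $\Z$-Hodge structures with monodromy group $G$. Let $\check D$ be the $G(\C)$-orbit of the Hodge filtration, and let $\Pi$ be a local period map with values in $\check D$. If $Z\subset\check D$ is an algebraic subvariety of codimension at least $\dim Y$, then no irreducible analytic germ of positive dimension in $\Pi^{-1}(Z)$ is Zariski dense in $Y$.
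\end{thm}

\begin{prop}\label{norelation}
There is no relation in which all the points $\alpha^{(j)}$ are generic.
\end{prop}

\begin{proof}
Suppose that there is one. For a relation of kind (I), all references to $\beta^{(j)}$ and $P'_a$ below are to be omitted.

{\bf Step 1}. We may assume that $\Omega$ is countable, and embed it in $\C$. The Taylor map $\omega\mapsto\sum_k\partial^k(\omega)T^k/k!$ is a homomorphism of differential rings $\Omega\to\C[[T]]$. We apply it to all the data. The matrices $R_{a,i}$ become complex matrices, and the points $\alpha^{(j)},\beta^{(j)}$ become a formal arc in $\M^r$ or $\M^{2r}$.

Let $Y$ be a resolution of singularities of the Zariski closure of this arc. The arc lifts to $Y$; let $z_0$ be its origin. Each morphism $\alpha^{(j)}\colon Y\to\M$ is nonconstant and sends $z_0$ to a generic point. We equip $Y$ with the direct sum of the pullbacks of $\V$, and use the notation of Theorem \ref{AS}.

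Let $Z\subset\check D$ be the Zariski closure of the image of the arc under $\Pi$. The holomorphic germs at $z_0$ that vanish on the arc form a prime ideal. It defines an irreducible analytic germ of positive dimension, which lies in $\Pi^{-1}(Z)$ and is Zariski dense in $Y$. Therefore
\begin{equation}\label{codim}
\operatorname{codim}_{\check D}Z<\dim Y .
\end{equation}

{\bf Step 2}. By Corollary \ref{full}, for each $a\in A$ the group $G$ acts on $(\alpha^{(j(a))})^*H_a$ through $\SL_N$. Let $\mathfrak s_a$ be the corresponding simple ideal. By Lemma \ref{linked}, it acts trivially on every pullback of $H_{a'}$ with $a'\in A\setminus\{a\}$.

It also acts trivially on $(\beta^{(j(a))})^*H_a$. Otherwise Lemma \ref{linked} and Proposition \ref{torelli}, applied at $z_0$, would give $C_{\alpha^{(j(a))}}\cong C_{\beta^{(j(a))}}$.

Consequently the $G$-equivariant map that retains only the subspaces $P_a$ and $P'_a$, $a\in A$, sends $\check D$ onto a product
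$$\prod_{a\in A}\Gr(h_a,N)\times\check D',$$
where $\check D'$ is the orbit that contains $(P'_a)$. This map is a fibre bundle, so the image of $Z$ still has codimension less than $\dim Y$, by \eqref{codim}. Write $P=(P_a)$, $P'=(P'_a)$ and $\Delta=\sum_{a\in A}h_a(N-h_a)$. We conclude that
\begin{equation}\label{lower}
\trdeg\,\C(P,P')/\C(P')>\Delta-\dim Y .
\end{equation}

{\bf Step 3}. Suppose that the relation is of kind (I), so that $\dim Y\le rs$. For $a\in B$, the subspace $M_aP_a$ is the sum of its intersections with the image and the kernel of $e_B$. Let these have dimensions $\sigma w$ and $\tau(N-w)$. The subspaces of this shape form a subvariety of $\Gr(h_a,N)$ of codimension
$$w(N-w)\bigl(\sigma(1-\tau)+\tau(1-\sigma)\bigr).$$
The number $h_a/N$ lies between $\sigma$ and $\tau$; say $\sigma\le h_a/N\le\tau$. The last factor is at least $\tau$ if $\tau\le1/2$, at least $1-\sigma$ if $\sigma\ge1/2$, and at least $1/2$ otherwise. So it is always at least $\min(h_a,N-h_a)/N$.

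Idempotents of rank $w$ depend on $2w(N-w)$ parameters. Counting these and the $\lambda_{j,i}$, we find
$$\trdeg\,\C(P)/\C\le rs+2mw(N-w)+\Delta-w(N-w)\Sigma .$$
Together with \eqref{lower} this gives $w(N-w)(\Sigma-2m)<2rs$, contrary to \eqref{first}.

{\bf Step 4}. Suppose that the relation is of kind (II), so that $\dim Y\le2rs$. Adjoin to $\C(P')$ the $2rs$ elements $\lambda$ of the two systems and the entries of the $u_B$. The subspace $u_BM'_aP'_a$ is defined over the resulting field, and it has codimension at most $w_0-1$ in $M_aP_a$. So $P_a$ depends on at most $(w_0-1)N$ further parameters. By \eqref{lower},
$$\Delta<4rs+mN^2+\tfrac12(p-1)(w_0-1)N .$$
On the other hand, $h(N-h)\ge\frac N2\min(h,N-h)$, so $\Delta\ge\Sigma N^2/2$. This contradicts \eqref{second}.
\end{proof}

\begin{cor}\label{open}
There is a dense open $\Q$-subvariety $U\subset\M$ such that no relation, for any pattern and over any differential field, has all its points $\alpha^{(j)}$ in $U$.
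\end{cor}

\begin{proof}
Choose dense open $\Q$-subvarieties $U_1\supset U_2\supset\cdots$ such that every dense open $\Q$-subvariety contains one of them. Suppose that for each $k$ there is a relation with all $\alpha^{(j)}$ in $U_k$. There are finitely many patterns and kinds, and for each of them the definition of a relation is a first-order condition on a finite tuple in a differential field. So a nonprincipal ultraproduct of these relations is a relation. Its points $\alpha^{(j)}$ lie in every $U_k$, and hence are generic. This contradicts Proposition \ref{norelation}.
\end{proof}

\section{Superelliptic Jacobians over $\ell$-adic fields}\label{ladic}

Let $\ell$ be an odd prime and $L$ a finite extension of $\Q_\ell$, with residue field $k$ and uniformizer $\pi$. Put $W=W(k)$ and $L_0=W[1/\ell]$. We write $D_{\mathrm{st}}$ for Fontaine's functor, and use $\pi$ to define the filtration on $D_{\mathrm{st}}\otimes_{L_0}L$. We first recall how $D_{\mathrm{st}}$ varies in a degenerating family of curves.

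\begin{lem}\label{HK}
Let $X$ be a stable curve over $W[[t_1,\dots,t_s]]$ that is smooth where $t_1\cdots t_e\ne0$. There exist
\begin{itemize}
\item an $L_0$-vector space $D$ with a Frobenius-semilinear bijection $\varphi$,
\item commuting nilpotent endomorphisms $R_1,\dots,R_e$ of $D$,
\item an isomorphism $\iota$, over the open unit polydisc, from $D\otimes\mathcal O$ to the first logarithmic de Rham cohomology of $X$, under which $\nabla=d+\sum R_i\,dt_i/t_i$,
\end{itemize}
with the following property. For each $L$-point $t$ of the polydisc with $t_1\cdots t_e\ne0$, there is an isomorphism of $\varphi$-modules
$$D\cong D_{\mathrm{st}}\bigl(H^1(X_{t,\bar L},\Q_\ell)\bigr)$$
under which the comparison map $D\otimes L\to H^1_{\mathrm{dR}}(X_t)$ is $\iota_t\circ\exp(-\sum\lambda_iR_i)$ for some $\lambda_i\in L$.
\end{lem}

\begin{proof}
With its natural log structure, $X$ is log smooth of Cartier type \cite{FKato}. Its logarithmic de Rham cohomology is free and computes log crystalline cohomology. So, after inverting $\ell$, it has a Frobenius structure for the lift $t_i\mapsto t_i^\ell$, compatible with base change \cite[Sect.~2]{HK}. Let $D$ be its fibre at the origin, and let the $R_i$ be the residues of $\nabla$. Iterating Frobenius (Dwork's trick) gives a unique $\varphi$-equivariant trivialization $\iota$ on the open polydisc that is the identity at the origin. In it, $\nabla$ has the stated form.

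Lift the point $t$ to a homomorphism $W[[t_1,\dots,t_s]]\to W[[T]]$, so that $t$ corresponds to $T=\pi$. We arrange that every $t_i$ maps into $TW[[T]]$, and that $t_i\mapsto T^{k_i}v_i(T)$ for $i\le e$, with $v_i(0)$ a Teichm\"uller unit. At $T=0$ this map of log schemes commutes with Frobenius. By base change, $(D,\varphi)$ is the Hyodo--Kato cohomology of the special fibre of $X_t$.

By its construction \cite[Sect.~5]{HK}, the Hyodo--Kato isomorphism is the value at $T=\pi$ of the Frobenius-equivariant trivialization over the $T$-disc. This is also the unique trivialization that is the identity at $T=0$ and in which $\nabla=d+R\,dT/T$ with $R$ constant and nilpotent. It therefore equals
$$\iota\circ\exp\Bigl(-\sum_i\log\bigl(v_i(T)/v_i(0)\bigr)R_i\Bigr).$$
It remains to apply the semistable comparison theorem \cite{Tsuji}.
\end{proof}

From now on $\ell$ is a primitive root modulo $p$. Then $E_\ell=E\otimes\Q_\ell$ is a field, and $V_\ell(J_\alpha)$ is an $N$-dimensional vector space over it. Let $U$ be as in Corollary \ref{open}.

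\begin{prop}\label{finite}
Suppose that $\zeta\in L$. Only finitely many $\alpha\in U(L)$ enjoy one of the following properties.
\begin{itemize}
\item[(a)] There is a $\Gal(\bar L/L)$-equivariant $E_\ell$-linear endomorphism of $V_\ell(J_\alpha)$ whose characteristic polynomial is, over $\bar\Q_\ell$, a product of two coprime factors of degree at least $w_0$.
\item[(b)] There are $\beta\in\M(L)$ with $C_\beta\not\cong C_\alpha$ and a $\Gal(\bar L/L)$-equivariant $E_\ell$-linear map $V_\ell(J_\alpha)\to V_\ell(J_\beta)$ of rank $>N-w_0$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that there is an infinite sequence of pairs $(\alpha,\beta)$ as in (b), with distinct $\alpha$. We will construct a relation of kind (II) with all its points $\alpha^{(j)}$ in $U$.

{\bf Step 1}. Replace $L$ by a finite Galois extension of $\Q_\ell$ that contains the $p$th roots of all elements of the original field. The compactification $\overline M_{0,n+1}$ is smooth and proper over $W$, and its boundary is a relative normal crossings divisor. Passing to a subsequence, we may assume that all the $\alpha$ reduce to one point of $\overline M_{0,n+1}(k)$.

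Write the completed local ring at this point as $W[[z_1,\dots,z_s]]$, where $z_1,\dots,z_e$ are cross-ratios that define the branches of the boundary. Put $z_i=t_i^p$ for $i\le e$, and $z_i=t_i$ for $i>e$. Each $\alpha$ comes from an $L$-point $t$ with all $|t_i|\le|\pi|$.

A loop around a boundary divisor acts on the curve by a lift of a Dehn twist, and the $p$th power of such a lift is unipotent on cohomology. So our family has stable reduction at the generic point of each divisor $t_i=0$, $i\le e$. By \cite{dJO}, it extends to a stable curve over $W[[t_1,\dots,t_s]]$.

Let $D,\varphi,R_i,\iota$ be given by Lemma \ref{HK}, and put $R_i=0$ for $i>e$. These data commute with $\delta$, so $D=\bigoplus D_a$. Let
$$Q_a(t)=\iota_t^{-1}(F_a(\alpha))\subset D_a\otimes L.$$
We do the same for the points $\beta$, and mark the resulting objects with a prime.

{\bf Step 2}. The map in (b) induces an $L_0$-linear map $u\colon D'\to D$ that commutes with $\varphi$ and $\delta$ and respects the filtrations. Its components $u_a$ have rank $>N-w_0$, and
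\begin{equation}\label{filtered}
u_a\exp\Bigl(\sum\lambda'_iR'_i\Bigr)Q'_a(t')\subset\exp\Bigl(\sum\lambda_iR_i\Bigr)Q_a(t)
\end{equation}
for some $\lambda_i,\lambda'_i\in L$ that do not depend on $a$.

Choose $\gamma\in\Gal(L/\Q_\ell)$ inducing the Frobenius automorphism of $L_0$. Since $\gamma(\zeta)=\zeta^\ell$, the map $\varphi$ sends $D_a$ onto $D_{\ell a}$. Consider the pattern with
$$A=\{\ell^{-i}\mid0\le i<(p-1)/2\},$$
in which the block of $\ell^{-i}$ is determined by $[i/r]$, and $j(\ell^{-i})$ is the remainder of $i$ modulo $r$. The element $c_B=\ell^{j(a)}a$ depends only on the block $B$ of $a$.

Choose $L_0$-bases of $D_{c_B}$ and $D'_{c_B}$. For $a\in B$, transport them to $D_a$ and $D'_a$ by $\varphi^{-j(a)}$. These bases are the same for all terms of the sequence. Let $u_B$ be the matrix of $u_{c_B}$. As $u$ commutes with $\varphi$, the matrix of $u_a$ is $\gamma^{-j(a)}(u_B)$.

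Apply $\gamma^j$, with $j=j(a)$, to the coordinates in \eqref{filtered}. We obtain
\begin{equation}\label{twisted}
u_B\exp\Bigl(\sum\lambda'_{j,i}R'_{a,i}\Bigr)\tilde Q'_a(\gamma^jt')\subset\exp\Bigl(\sum\lambda_{j,i}R_{a,i}\Bigr)\tilde Q_a(\gamma^jt)
\end{equation}
for all $a\in B$. Here $\lambda_{j,i}=\gamma^j(\lambda_i)$, and $R_{a,i}$ is the $\gamma^j$-conjugate of the matrix of $R_i$ on $D_a$. The analytic map $\tilde Q_a$ is obtained by applying $\gamma^j$ to the coefficients of the power series that define $Q_a$.

{\bf Step 3}. Let $\mathcal A$ be the affinoid $L$-algebra of the closed polydisc of radius $|\pi|$ in independent sets of variables $t^{(j)},t'^{(j)}$, $0\le j<r$. Let $\mathcal A^*$ be obtained from it by inverting the boundary coordinates. The $\gamma^j$-conjugates of our two charts, written in the variables $t^{(j)}$ and $t'^{(j)}$, are points $\alpha^{(j)},\beta^{(j)}\in\M(\mathcal A^*)$.

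Recall that $(H_a,F_a,\nabla)$ is defined over $\Q$. So for $j=j(a)$ the conjugate of $\iota$ gives a basis of $H_a(\alpha^{(j)})$ in which the Hodge subspace is $\tilde Q_a(t^{(j)})$ and
\begin{equation}\label{conn}
\nabla=d+\sum_iR_{a,i}\,dt_i^{(j)}/t_i^{(j)} .
\end{equation}
The same holds for $\beta^{(j)}$.

Each term of our sequence defines the point $(\gamma^jt,\gamma^jt')_j$ of the polydisc. At this point $\alpha^{(j)}$ and $\beta^{(j)}$ take the values $\gamma^j\alpha$ and $\gamma^j\beta$. Fix a nonprincipal ultrafilter on the set of terms, and use ``almost all'' in its sense. The elements of $\mathcal A$ that vanish at almost all of these points form a prime ideal $\mathfrak P$. Let $\mathcal K$ be the fraction field of $\mathcal A/\mathfrak P$.

A constructible condition with coefficients in $\mathcal A^*$ that holds for all terms also holds over $\mathcal K$. Hence $\alpha^{(j)}\in U(\mathcal K)$ and $C_{\alpha^{(j)}}\not\cong C_{\beta^{(j)}}$. For the same reason, by Chevalley's theorem, the inclusions \eqref{twisted}, with $t^{(j)},t'^{(j)}$ in place of $\gamma^jt,\gamma^jt'$, have a solution $(u_B,\lambda_{j,i},\lambda'_{j,i})$ over $\bar{\mathcal K}$ in which every $u_B$ has rank $>N-w_0$.

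{\bf Step 4}. By Noether normalization, $\mathcal A/\mathfrak P$ is finite over a Tate algebra. The partial derivatives of the Tate algebra extend to derivations of $\mathcal K$ that obey the chain rule for analytic functions. Their common constants are algebraic over $L$.

The points $\gamma^j\alpha$ are distinct for distinct terms, so some coordinate of $\alpha^{(j)}$ is transcendental over $L$. A general $L$-linear combination $\partial$ of these derivations therefore satisfies $\partial\alpha^{(j)}\ne0$ for all $j$.

Extend $\partial$ to $\bar{\mathcal K}$. For each boundary coordinate $\tau$, adjoin an indeterminate $\log\tau$ with derivative $\partial\tau/\tau$. Call the resulting differential field $\Omega$. By \eqref{conn},
$$P_a=\exp\Bigl(\sum_{i\le e}\log t_i^{(j)}\cdot R_{a,i}\Bigr)\tilde Q_a(t^{(j)}),\qquad j=j(a),$$
is an $a$-period of $\alpha^{(j)}$. Define $P'_a$ in the same way. After subtracting the logarithms from the corresponding $\lambda_{j,i}$ and $\lambda'_{j,i}$, the inclusions \eqref{twisted} become a relation of kind (II). This contradicts Corollary \ref{open}.

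{\bf Step 5}. Finally, suppose that infinitely many $\alpha$ satisfy (a). We may assume that the degrees $w$ and $N-w$ of the two factors are the same for all of them. Repeat Steps 1 and 2 with $D'=D$ and $t'=t$. Then \eqref{twisted} says that $u_B$ preserves the subspace on its right-hand side, for each $a\in B$.

The characteristic polynomial of $u_B$ is a conjugate of the one in (a). So some polynomial in $u_B$, with coefficients in $\bar L$, is an idempotent $e_B$ of rank $w$. It preserves the same subspaces. Steps 3 and 4, without the primed variables, now give a relation of kind (I) with all its points in $U$. This again contradicts Corollary \ref{open}.
\end{proof}

\section{Jacobians over fields of bounded degree}\label{proofs}

An ordering of the roots of $f\in\PP_n$, followed by an affine substitution, gives a point $\alpha\in\M$. There is an isomorphism $C_f\cong C_\alpha$ that commutes with $\delta$. Both $\alpha$ and this isomorphism are defined over an extension of degree at most $p\cdot n!$ of the field of coefficients of $f$.

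Let $\UU$ be the set of $f$ such that $\alpha\in U$ for every ordering. It is a dense open $\Q$-subvariety of $\PP_n$. We will use repeatedly the fact that an $\ell$-adic field has only finitely many extensions of given degree.

\begin{proof}[Proof of Theorem \ref{local}]
Replace $L$ by the compositum of its extensions of degree at most $p\cdot n!$. If $C_f\not\cong C_g$, the point $\alpha$ attached to $f$ has property (b) of Proposition \ref{finite}. There are only finitely many such points.
\end{proof}

The {\sl rank} of a $\delta$-stable abelian subvariety of $J_\alpha$ will mean the $E$-dimension of its first rational homology group. The space $\Hom(J_\alpha,J_\beta)\otimes\Q$ is a module over $E\otimes_\Q E\cong\prod_{b\in\F_p^*}E$. It is therefore the direct sum of the subspaces
$$\Hom_b=\{u\mid u\delta=\delta^bu\},\qquad b\in\F_p^*.$$
The {\sl rank} of $u\in\Hom_b$ is the rank of its image.

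\begin{lem}\label{linear}
If $u\in\Hom_b$ has rank $>N-w_0$, then $b=1$.
\end{lem}

\begin{proof}
The map $u^*\colon H_a(\beta)\to H_{ab}(\alpha)$ respects the Hodge subspaces, and its kernel has dimension at most $w_0-1\le N/5$. So $h_a-h_{ab}\le N/5$. Replacing $a$ by $-a$ gives $|h_a-h_{ab}|\le N/5$ for all $a$. Now apply Lemma \ref{multiplier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an odd prime $\ell$ that is a primitive root modulo $p$, and an embedding $\bar\Q\subset\bar\Q_\ell$. Let $\alpha,\beta$ be points of $\M$ attached to $f,g\in\PP_n(d)$.

All endomorphisms of $J_\alpha\times J_\beta$ are defined over the field of its $3$-torsion points \cite{Silverberg}. The degree of this field is bounded in terms of $p$, $n$ and $d$. Hence there is a single finite extension $L$ of $\Q_\ell(\zeta)$ over which all these points and endomorphisms are defined. Let $\mathcal E_d$ consist of the curves $C_f$, $f\in\UU\cap\PP_n(d)$, for which $\alpha$ has property (a) or (b) of Proposition \ref{finite}. It is finite.

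Let $f\in\UU\cap\PP_n(d)$ with $C_f\notin\mathcal E_d$. Up to isogeny, $J_\alpha$ is a product of minimal nonzero $\delta$-stable abelian subvarieties. No partial product has rank between $w_0$ and $N-w_0$, since the projector onto it would give (a). If all the factors had rank less than $w_0$, some partial product would have rank between $w_0$ and $2w_0-2\le N-w_0$. So one factor $Z$ has rank $>N-w_0$.

Suppose that $J_\alpha$ is isogenous to $J_\beta$. Some component $u\in\Hom_b$ of the isogeny is nonzero on $Z$. By the minimality of $Z$, the rank of $u$ is greater than $N-w_0$. By Lemma \ref{linear}, $u$ commutes with $\delta$. Since $\alpha$ does not have property (b), we conclude that $C_\alpha\cong C_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homs}]
We keep the same set $\mathcal E_d$; now $w_0=1$. The centralizer of $\delta$ in $\End(J_\alpha)\otimes\Q$ is a semisimple $E$-algebra. If it were larger than $E$, it would contain an element with at least two distinct eigenvalues on the $E_\ell$-space $V_\ell(J_\alpha)$. Then $\alpha$ would have property (a). So this centralizer is $E$.

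In particular, $J_\alpha$ has no proper nonzero $\delta$-stable abelian subvariety. Taking $\beta=\alpha$, every nonzero element of $\Hom_b$ therefore has rank $N$, and Lemma \ref{linear} gives $b=1$. Hence $\End(J_\alpha)\otimes\Q=E$. Since $\Z[\zeta]$ is the maximal order of $E$, we get $\End(J_\alpha)=\Z[\delta]$.

Thus $J_f$ is simple. As $\dim J_g=\dim J_f$, every nonzero homomorphism $J_f\to J_g$ is an isogeny. It remains to apply Theorem \ref{main}.
\end{proof}

\end{document}
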